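\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{hypothesis}[thm]{Hypothesis}
\newtheorem{rmk}[thm]{Remark}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\def\half{\tfrac12}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\Nc{{\mathcal N}}
\def\one{{\mathbf 1}}

\title{Pair correlation and the values of the Riemann zeta function: the microscopic landscape without the Riemann hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Montgomery's pair correlation conjecture implies Ramachandra's conjecture that the values $\zeta(\frac12+it)$ are dense in the complex plane. The Riemann hypothesis is not assumed. We obtain in fact an exact limit law: the arc length of the curve $t\mapsto\zeta(\frac12+it)$, divided by the number of zeros, converges to the measure with density $1/(2\pi|w|)$. The main tool is an unconditional product formula for $\zeta$ on the scale of the mean spacing of its zeros. With it we show that the conjecture of Chhaibi, Najnudel and Nikeghbali on the microscopic limit of $\zeta$ is equivalent to the GUE conjecture for the ordinates of the zeros. We also show that the GUE conjecture alone makes the size, the phase and the local shape of $\zeta$ asymptotically independent. It follows that it implies Selberg's conjecture that three quarters of the solutions of $\zeta(s)=a$, for $a\neq0$, lie to the left of the critical line.
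\end{abstract}

\tableofcontents

\section{Introduction}

Random matrix theory makes two kinds of predictions about the Riemann zeta function. The first goes back to Montgomery \cite{Mon73} and concerns the spacings of the zeros. The second starts with Keating and Snaith \cite{KS00} and concerns the values on the critical line. Chhaibi, Najnudel and Nikeghbali \cite{CNN17} linked the two. They constructed the scaling limit $\xi_\infty$ of the characteristic polynomial of a Haar unitary matrix, and conjectured that it describes $\zeta$ in a window containing a bounded number of zeros.

One would like to know how much of the value distribution of $\zeta$ is already contained in the statistics of its zeros. There is an evident obstacle. The zeros near a given height determine $\zeta$ there only up to a constant factor, and by Selberg's central limit theorem this factor is almost always very large or very small. The heights at which $\zeta(\half+it)$ lies in a fixed disc avoiding the origin thus have density zero, and a limit theorem in law does not seem to see them. Such questions have therefore been approached through strong forms of the moment conjectures.

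We show that the zeros suffice. When the constant factor is large, the curve $t\mapsto\zeta(\half+it)$ crosses bounded regions along almost straight lines through the origin, one for each simple zero. The direction of the line is given by the position of the zero between two Gram points, and pair correlation controls these positions. Our results are the following.

\begin{enumerate}
\item \textbf{Denseness on the critical line.} Bohr and Courant \cite{BC14} proved that $\zeta(\sigma+i\R)$ is dense in $\C$ for $\half<\sigma\le1$. Ramachandra conjectured that this remains true for $\sigma=\half$; see the notes to Chapter XI of \cite{Tit86}. To our knowledge this is open even under the Riemann hypothesis. Kowalski and Nikeghbali \cite{KN12} deduced it from a uniform version of the Keating--Snaith conjecture for complex moments. We deduce it from the pair correlation conjecture alone, and we find the limiting distribution of the arc length of the curve.

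\item \textbf{The microscopic landscape.} Under the Riemann hypothesis and the GUE conjecture, the convergence predicted in \cite{CNN17} follows from the work of Sodin \cite{Sod18} (see also \cite{NN22}), and Rodgers \cite{Rod17} proved the convergence of the moments of ratios. We remove the Riemann hypothesis from the convergence in law and prove the converse. We also determine the joint limit of the landscape with the size and the phase of $\zeta$, which the normalization of \cite{CNN17} discards.

\item \textbf{The roots of $\zeta(s)=a$.} For $a\ne0$, Selberg \cite{Sel92} showed under the Riemann hypothesis that half of these roots lie well to the left of the critical line, and that most of the others are extremely close to it. He conjectured that in total three quarters lie to the left and one quarter to the right. Lester \cite{Les15} proved that at most half lie on the line. We prove that Selberg's conjecture follows from the GUE conjecture, again without the Riemann hypothesis.
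\end{enumerate}

We stress that none of these three conjectures is proved here outright. What we prove is that each follows from a standard conjecture on the ordinates of the zeros. The results which need no hypothesis are Theorem \ref{thm:landscape}, Proposition \ref{prop:ray} and those of Section \ref{sec:product}.

Two ideas are borrowed. The use of the alternative ``very large or very small'' on windows containing many zeros comes from Selberg \cite{Sel92} and from Bombieri and Hejhal \cite{BH95}. That pair correlation forces almost all zeros to be simple and on the line is due to Gallagher and Mueller \cite{GM78} and to Goldston, Lee, Schettler and Suriajaya \cite{GLSS25}.

\subsection{The zeros of the zeta function and the random matrix conjectures}

We list the non-trivial zeros $\rho=\beta+i\gamma$ with multiplicity. Sums over zeros, or over pairs of zeros, refer to the entries of this list. Hardy's function is $Z(t)=e^{i\theta(t)}\zeta(\half+it)$, where $\theta$ is the Riemann--Siegel function. It is real for real $t$. We put
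$$L=\log T,\qquad N_T=\frac{TL}{2\pi},\qquad K(u)=\frac{\sin\pi u}{\pi u},$$
so that the number of zeros with $T<\gamma\le2T$ is asymptotic to $N_T$.

Let $\tau$ be uniform on $[T,2T]$, and define
\begin{equation}\label{eq:defs}
g_T(z)=\zeta\Big(\half+i\tau-\frac{2\pi iz}{L}\Big),\qquad
\xi_T(z)=\frac{g_T(z)}{g_T(0)},\qquad
A_T=\frac{\log|g_T(0)|}{\sqrt{\half\log L}}.
\end{equation}
On any fixed disc, $\xi_T$ is holomorphic for large $T$. Convergence of functions always means uniform convergence on compact sets. The zero $\rho$ of $\zeta$ corresponds to the zero
$$y_\rho=\frac{L}{2\pi}\big(\tau-\gamma+i(\beta-\half)\big)$$
of $\xi_T$. We write $x_\rho=\Re y_\rho$, and $E_T$ for the point process formed by the $x_\rho$. Since $\rho$ and $1-\bar\rho$ have the same ordinate, a zero off the critical line produces a multiple point of $E_T$.

The two hypotheses below involve only the ordinates.

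\begin{hypothesis}[PC]
For every $\lambda>0$, as $T\to\infty$,
$$\frac1{N_T}\#\Big\{(\rho,\rho'):\ T<\gamma,\gamma'\le2T,\ \ 0<\gamma-\gamma'\le\frac{2\pi\lambda}{L}\Big\}\longrightarrow\int_0^\lambda\big(1-K(u)^2\big)\,du .$$
\end{hypothesis}

\begin{hypothesis}[GUE]
The process $E_T$ converges in law, for the vague topology, to the determinantal process $E_\infty$ with kernel $K(x-y)$.
\end{hypothesis}

The first is Montgomery's pair correlation conjecture. The second follows from its extension to correlations of all orders \cite{RS96}. Working on $[T,2T]$ rather than on $[0,T]$ is only a convenience: for all the limits in this paper, one passes from one to the other by dyadic summation and by subtraction.

By \cite[Theorem 1.5 and Section 2.2]{CNN17}, the points of $E_\infty$ can be numbered so that $y_k=k+O(\log(2+|k|))$ almost surely, and the function of Chhaibi, Najnudel and Nikeghbali is
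\begin{equation}\label{eq:xi}
\xi_\infty(z)=e^{i\pi z}\lim_{M\to\infty}\prod_{y\in E_\infty,\ |y|\le M}\Big(1-\frac zy\Big).
\end{equation}
The product in \cite{CNN17} is truncated by index instead. The two truncations differ by $O(\log M)$ factors of the form $1+O(|z|/M)$, so they have the same limit. For the same reason, if $x$ is real, then $\xi_\infty(x+z)/\xi_\infty(x)$ is the function attached by \eqref{eq:xi} to the translated process $E_\infty-x$. Conjecture 4.1 of \cite{CNN17} asserts that $\xi_T$ converges in law to $\xi_\infty$.

\subsection{The landscape, the curve and the $a$-points}

We begin with the statement on the landscape.

\begin{thm}\label{thm:landscape}
Unconditionally, the family $(\xi_T)$ is tight as $T\to\infty$, and the following assertions are equivalent:
\begin{enumerate}
\item[(a)] Hypothesis GUE holds;
\item[(b)] $\xi_T$ converges in law to $\xi_\infty$;
\item[(c)] $\big(A_T,\ e^{i\theta(\tau)},\ \sgn Z(\tau),\ \xi_T\big)$ converges in law to $(\Nc,U,\epsilon,\xi_\infty)$, where the four variables are independent, $\Nc$ is a standard real Gaussian, $U$ is uniform on the unit circle and $\epsilon$ is a uniform sign.
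\end{enumerate}
\end{thm}

The next corollary concerns questions studied in \cite{GI17} and \cite{HH19}. A Gram interval is an interval between two consecutive solutions of $\theta(t)\in\pi\Z$.

\begin{corollary}
Assume Hypothesis GUE. Then $Z(t)$ is positive for asymptotically half of the $t\in[T,2T]$, and $\arg\zeta(\half+it)$ is equidistributed modulo $2\pi$. For each $k\ge0$, the proportion of Gram intervals containing exactly $k$ ordinates tends to the probability that $E_\infty$ has $k$ points in $[0,1]$.
\end{corollary}

\begin{proof}
The first two claims follow from (c), since $\zeta(\half+i\tau)=e^{-i\theta(\tau)}Z(\tau)$. The Gram intervals in $[T,2T]$ all have length $(1+o(1))2\pi/L$. In the variable $z$, the one containing $\tau$ is $[v-1+o(1),v+o(1)]$, where $v$ is the fractional part of $\theta(\tau)/\pi$. By (c), $v$ is asymptotically independent of the zeros, and $E_\infty$ is stationary.
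\end{proof}

Our main theorem needs only the pair correlation.

\begin{thm}\label{thm:curve}
Assume Hypothesis PC. For every continuous function $f$ on $\C$ with compact support,
\begin{equation}\label{eq:curve}
\frac1{N_T}\int_T^{2T}f\big(\zeta(\half+it)\big)\,\big|\zeta'(\half+it)\big|\,dt\ \underset{T\to\infty}{\longrightarrow}\ \frac1{2\pi}\int_\C f(w)\,\frac{dA(w)}{|w|},
\end{equation}
where $dA$ is the area measure. If Hypothesis PC holds only along a sequence of values of $T$, then \eqref{eq:curve} holds along this sequence.
\end{thm}

\begin{corollary}
If Hypothesis PC holds along at least one sequence $T\to\infty$, then the set $\{\zeta(\half+it):t\in\R\}$ is dense in $\C$.
\end{corollary}

\begin{proof}
Apply \eqref{eq:curve} to a non-zero function $f\ge0$ supported in a given disc.
\end{proof}

Without any hypothesis we lose control of the directions, but not of the radial part.

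\begin{proposition}\label{prop:ray}
Unconditionally, the closure of $\{\zeta(\half+it):t\in\R\}$ contains a half-line issued from the origin. Moreover, there are absolute constants $c,C>0$ with the following property. For fixed $0\le r<R$ and large $T$, the length of the part of the curve $(\zeta(\half+it))_{T\le t\le2T}$ lying in $\{r\le|w|\le R\}$ is between $c(R-r)N_T$ and $CRN_T$.
\end{proposition}

Finally, for $a\in\C$, let $N_a^-(T)$, $N_a^0(T)$ and $N_a^+(T)$ be the numbers of roots of $\zeta(s)=a$ with $T<\Im s\le2T$ lying respectively to the left of, on, and to the right of the critical line, counted with multiplicity.

\begin{thm}\label{thm:apoints}
Assume Hypothesis GUE. For every $a\ne0$,
$$\frac{N_a^-(T)}{N_T}\longrightarrow\frac34,\qquad\frac{N_a^0(T)}{N_T}\longrightarrow0,\qquad\frac{N_a^+(T)}{N_T}\longrightarrow\frac14 .$$
\end{thm}

\subsection{Outline of the paper}

In Section \ref{sec:product} we prove the product formula for $\xi_T$ and deduce a moment bound, which later provides all the uniform integrability we need. Theorem \ref{thm:landscape} is proved in Section \ref{sec:landscape}. Section \ref{sec:curve} contains the proofs of Theorem \ref{thm:curve} and Proposition \ref{prop:ray}, and does not depend on Section \ref{sec:landscape}. Theorem \ref{thm:apoints} is proved in Section \ref{sec:apoints}.

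Throughout, $\|\cdot\|_p$ is the $L^p$ norm with respect to $\tau$. Parameters such as $R$ and $M$ are fixed while $T\to\infty$.

\section{An unconditional product formula}\label{sec:product}

\subsection{Estimates for the rescaled zeros}

We use four classical facts, all unconditional.

\begin{enumerate}
\item[(F1)] The number of zeros with $0<\gamma\le u$ is $N(u)=\theta(u)/\pi+1+S(u)$, where $S(u)\ll\log u$ and $\theta'(u)=\half\log(u/2\pi)+O(u^{-2})$ \cite{Tit86}. In particular, $O(\log(2+|u|))$ zeros satisfy $|\gamma-u|\le1$.
\item[(F2)] Uniformly for $0<h\le1$ (Fujii \cite{Fuj75}, Tsang \cite{Tsa86}, Selberg \cite{Sel46}),
$$\int_T^{2T}\big(S(u+h)-S(u)\big)^4du\ll T\log^2(2+hL),\qquad\int_T^{2T}S(u)^4\,du\ll T(\log L)^2 .$$
\item[(F3)] Uniformly for $\sigma\ge\half$, the number of zeros with $\beta>\sigma$ and $0<\gamma\le T$ is $\ll T^{1-(\sigma-1/2)/4}L$ (Selberg \cite{Sel46}).
\item[(F4)] $A_T$ converges in law to a standard real Gaussian variable (Selberg; see \cite{RS17}).
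\end{enumerate}

Let $n(x)$ be the number of points of $E_T$ in $(0,x]$ if $x\ge0$, and minus their number in $(x,0]$ if $x<0$. Put $\Delta(x)=n(x)-x$ and $\nu_j=n(j+1)-n(j)$.

\begin{lemma}\label{lem:zeros}
Uniformly for real $x$ and integer $j$ with $|x|,|j|\le\sqrt T$,
\begin{gather}
\|\Delta(x)\|_4\ll\sqrt{\log(2+|x|)}+\frac{|x|}{L},\qquad\|\nu_j\|_4\ll1,\label{eq:count}\\
\E\sum_{j<x_\rho\le j+1}|\Im y_\rho|^4\ll1,\qquad\Big\|\sum_{j<x_\rho\le j+1}|\Im y_\rho|\Big\|_2\ll1 .\label{eq:depth}
\end{gather}
\end{lemma}

\begin{proof}
Almost surely $n(x)=N(\tau)-N(\tau-2\pi x/L)$. By (F1),
$$\Delta(x)=S(\tau)-S(\tau-2\pi x/L)+O(|x|/L).$$
The bound on $\Delta$ follows from the first part of (F2) if $2\pi|x|\le L$, and from the second part otherwise. The bound on $\nu_j$ is the case $x=1$, applied at the height $\tau-2\pi j/L$.

For a fixed zero, $x_\rho$ is uniform on an interval of length $N_T$. Hence
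$$\E\sum_{j<x_\rho\le j+1}|\Im y_\rho|^4\le\frac1{N_T}\sum_{T/2\le\gamma\le3T}\big(L|\beta-\half|\big)^4,$$
which is $O(1)$ by (F3) and the symmetry of the zeros. For a random number $\nu$ of non-negative random variables $a_i$, the inequalities of H\"older and Cauchy--Schwarz give
\begin{equation}\label{eq:holder}
\E\Big(\sum a_i\Big)^2\le\E\Big[\nu^{3/2}\Big(\sum a_i^4\Big)^{1/2}\Big]\le\big(\E\,\nu^3\big)^{1/2}\Big(\E\sum a_i^4\Big)^{1/2}.
\end{equation}
This proves the last estimate.
\end{proof}

\subsection{Product representation of the ratio}

The following proposition says that the distant zeros, whether or not they are on the critical line, only produce the factor $e^{i\pi z}$.

\begin{proposition}\label{prop:product}
Let $R\ge1$ and $M\ge2R+2$. For $|z|\le R$ we have
\begin{equation}\label{eq:product}
\xi_T(z)=\exp\big(i\pi z+e_{T,M}(z)\big)\prod_{|x_\rho|\le M}\Big(1-\frac z{y_\rho}\Big),
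\end{equation}
where $e_{T,M}$ is holomorphic and
$$\limsup_{T\to\infty}\Big\|\sup_{|z|\le R}|e_{T,M}(z)|\Big\|_2\ll_R\frac{\sqrt{\log M}}{M}.$$
\end{proposition}

\begin{proof}
Put $H=3L/4\pi$, so that $z=iH$ corresponds to the point $2+i\tau$. We subtract the partial fraction expansions of $\zeta'/\zeta$ at $\half+i\tau-2\pi iz/L$ and at $2+i\tau$. The difference of the Gamma terms, the polar terms and $(\zeta'/\zeta)(2+i\tau)$ are all $O(1)$. After multiplication by $-2\pi i/L$ we get
\begin{equation}\label{eq:hadamard}
\frac{\xi_T'}{\xi_T}(z)=\sum_\rho\Big(\frac1{z-y_\rho}-\frac1{iH-y_\rho}\Big)+O\Big(\frac1L\Big)
=\sum_{|x_\rho|\le M}\frac1{z-y_\rho}+\sum_\rho k_z(y_\rho)+O\Big(\frac1L\Big),
\end{equation}
where
$$k_z(w)=\frac{\one_{|\Re w|>M}}{z-w}-\frac1{iH-w}.$$
Let $|z|\le R$, and let $w=x+iv$ with $|v|\le L/4\pi$ and $|x|\ne M$. We have $|iH-w|\ge\max(|x|,L/2\pi)$, and $|z-w|\ge|x|/2$ if $|x|>M$. So for $L\ge M$,
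\begin{equation}\label{eq:kernel}
k_z'(w)\ll\frac1{M^2+x^2},\qquad\text{and if }|x|>L,\qquad k_z(w)\ll\frac L{x^2},\quad k_z'(w)\ll\frac L{|x|^3}.
\end{equation}
We now evaluate $\sum_\rho k_z(y_\rho)$ in three steps. All the bounds are uniform in $z$.

\paragraph{Moving the zeros to the line.} By \eqref{eq:kernel},
$$\sum_\rho|k_z(y_\rho)-k_z(x_\rho)|\ll\sum_\rho\frac{|\Im y_\rho|}{M^2+x_\rho^2}.$$
By \eqref{eq:depth}, the terms with $|x_\rho|\le\sqrt T$ have a sum of $L^2$ norm $O(1/M)$. The other terms contribute $O(L^2/\sqrt T)$, by (F1) and the bound $|\Im y_\rho|\le L$.

\paragraph{The mean density.} We write $\sum_\rho k_z(x_\rho)=\int k_z(x)\,dx+\int k_z(x)\,d\Delta(x)$. Since $\int_{-B}^Bdx/(iH-x)\to-i\pi$ as $B\to\infty$,
$$\int_\R k_z(x)\,dx=i\pi+\int_M^\infty\frac{2z\,dx}{z^2-x^2}=i\pi+O(R/M).$$

\paragraph{The fluctuations.} An integration by parts gives
$$\int k_z\,d\Delta\ll\frac{|\Delta(M)|+|\Delta(-M)|}{M}+\int_{|x|\le L}\frac{|\Delta(x)|}{M^2+x^2}\,dx+\int_{|x|>L}\frac{L|\Delta(x)|}{|x|^3}\,dx .$$
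For $|x|>\sqrt T$ we use the bound $\Delta(x)\ll|x|\log(T+|x|)$, which follows from (F1). It shows that there is no boundary term at infinity, and that this range contributes $O(L^2/\sqrt T)$. For $|x|\le\sqrt T$ we use \eqref{eq:count} and Minkowski's inequality. The $L^2$ norm of the right-hand side is then $O(\sqrt{\log M}/M)+o(1)$.

\medskip
Thus $\xi_T'/\xi_T-i\pi-\sum_{|x_\rho|\le M}(z-y_\rho)^{-1}$ is holomorphic on $|z|\le R$, and its supremum has $L^2$ norm $O_R(\sqrt{\log M}/M)+o(1)$. We take for $e_{T,M}$ its primitive vanishing at $0$.
\end{proof}

For $R\ge1$ we define
$$\Lambda_R=\log\sup_{|z|\le R}|\xi_T(z)|\ge0 .$$

\begin{corollary}\label{cor:sup}
For every $R\ge1$, $\limsup_{T\to\infty}\|\Lambda_R\|_2<\infty$.
\end{corollary}

\begin{proof}
Take $M=2R+2$ in \eqref{eq:product}. Then
$$\Lambda_R\le\pi R+\sup_{|z|\le R}|e_{T,M}(z)|+\sum_{|x_\rho|\le M}\log\Big(1+\frac R{|x_\rho|}\Big).$$
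The intensity of $E_T$ on $[-M,M]$ is bounded, and $\log^4(1+R/|x|)$ is locally integrable. So the last sum is bounded in $L^2$, by \eqref{eq:holder} and \eqref{eq:count}.
\end{proof}

\subsection{On the phase and the level sets}

We set
$$Z_T(z)=Z\Big(\tau-\frac{2\pi z}L\Big),\qquad\varphi_T(z)=-\theta\Big(\tau-\frac{2\pi z}L\Big),\qquad\Xi_T(z)=\frac{Z_T(z)}{Z_T(0)},$$
so that $g_T=e^{i\varphi_T}Z_T$. These functions are real on the real axis. By Stirling's formula, on any fixed disc,
\begin{equation}\label{eq:phase}
\varphi_T'(z)=\pi+O(1/L),\qquad\varphi_T(z)=-\theta(\tau)+\pi z+o(1),\qquad\Xi_T(z)=e^{-i\pi z+o(1)}\xi_T(z).
\end{equation}
In particular $\sup_{|z|\le R}|\Xi_T(z)|\le e^{4R+\Lambda_R}$ for large $T$.

Corollary \ref{cor:sup} will be used through the following standard lemma.

\begin{lemma}\label{lem:jensen}
Let $h$ be holomorphic on $|z|\le4R$, with $|h|\le m$ there. Let $|z_0|\le R$ with $h(z_0)\neq0$, and put $J=\log(m/|h(z_0)|)$. Then $h$ has $O(J)$ zeros in $|z|\le R$, and for every segment $I$ contained in this disc,
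$$\int_I\log\frac m{|h(z)|}\,|dz|\ll_RJ .$$
\end{lemma}

\begin{proof}
We work in the disc of center $z_0$ and radius $3R$. The first claim is Jensen's formula. For the second, the Poisson--Jensen formula writes $\log(m/|h|)$ as the sum of a non-negative harmonic function and of Green functions $G(\cdot,w)$, one for each zero $w$. By Harnack's inequality and the integrability of the logarithm, the integral of each term over $I$ is at most a constant times its value at $z_0$.
\end{proof}

\section{Proof of Theorem \ref{thm:landscape}}\label{sec:landscape}

\subsection{From the zeros to the function and back}

Tightness follows from Corollary \ref{cor:sup} and Montel's theorem.

Assume (a) and fix $M$. The configurations with a multiple point in $[-M,M]$ form a closed set, which has probability zero for $E_\infty$. Hence, with probability tending to one, $y_\rho=x_\rho$ for all the zeros with $|x_\rho|\le M$. The map sending a configuration to the polynomial $\prod_{|x|\le M}(1-z/x)$ is continuous at configurations which avoid $0$ and $\pm M$. Therefore
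$$e^{i\pi z}\prod_{|x_\rho|\le M}\Big(1-\frac z{y_\rho}\Big)\ \longrightarrow\ e^{i\pi z}\prod_{y\in E_\infty,\ |y|\le M}\Big(1-\frac zy\Big)$$
in law. The right-hand side tends to $\xi_\infty$ as $M\to\infty$. The left-hand side differs from $\xi_T$ by $\xi_T(1-e^{-e_{T,M}})$. By Proposition \ref{prop:product} and tightness, this difference tends to zero in probability when $T\to\infty$ and then $M\to\infty$. This proves (b).

Conversely, assume (b). By Hurwitz's theorem, the $y_\rho$ converge in law to $E_\infty$ as a point process in $\C$. By \eqref{eq:depth}, the expected number of zeros with $|x_\rho|\le M$ and $|\Im y_\rho|>B$ is $O(M/B^4)$. So the real parts converge as well, which is (a).

Since (c) trivially implies (b), it remains to deduce (c) from (b).

\subsection{On the parity of the sine process}

In this subsection, $n_\infty(u)$ is the number of points of $E_\infty$ in $(0,u]$. If $X$ is a function of the configuration, $X_u$ denotes its value at $E_\infty-u$. The sine process is mixing \cite[Theorem 7]{Sos00}. We need the following complement.

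\begin{lemma}\label{lem:parity}
For all square-integrable $X$ and $X'$, we have $\E\big[X\,X'_u\,(-1)^{n_\infty(u)}\big]\to0$ as $u\to+\infty$.
\end{lemma}

\begin{proof}
Consider the variables $\prod_{y\in E_\infty}h(y)$, where $h$ is continuous, takes values in $(0,1]$, and equals $1$ outside a compact set. They form a multiplicative class generating the $\sigma$-algebra, so their span is dense in $L^2$. We may thus assume that $X$ and $X'$ are of this form. Then
$$X\,X'_u\,(-1)^{n_\infty(u)}=\prod_{y\in E_\infty}h_u(y),$$
where $h_u$ is real and $|h_u|\le1$. Moreover, for some fixed $B$, we have $h_u=-1$ on $(B,u-B)$ and $h_u=1$ outside $[-B,u+B]$.

Let $P$ be the orthogonal projection of $L^2(\R)$ with kernel $K(x-y)$. The expectation of the product is the Fredholm determinant of the self-adjoint contraction $Q=Ph_uP$, acting on the range of $P$. Since $(\det Q)^2\le\exp(-\tr(P-Q^2))$, it suffices to observe that
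\begin{align*}
\tr(P-Q^2)&=\tr\big(P(1-h_u^2)P\big)+\|(1-P)h_uP\|_{HS}^2\\
&\ge\frac12\iint\big(h_u(x)-h_u(y)\big)^2K(x-y)^2\,dx\,dy\ \ge\ 4\int_B^{u-B}\!\!\int_{-\infty}^{-B}K(x-y)^2\,dy\,dx .
\end{align*}
The last integral tends to infinity with $u$.
\end{proof}

\subsection{Independence of the size and of the phase}

Assume (b). Let $\psi$ be a bounded Lipschitz function on $\R$. Let $\Phi$ be a bounded continuous functional of a holomorphic function, depending only on its restriction to a fixed disc. For $k\in\Z$ and $j\in\{0,1\}$, put
$$I_T=\E\big[\psi(A_T)\,e^{ik\theta(\tau)}(\sgn Z(\tau))^j\,\Phi(\xi_T)\big].$$
Let $\kappa=\E\,\Phi(\xi_\infty)$ if $k=j=0$, and $\kappa=0$ otherwise. To prove (c) we must show that $I_T\to\kappa\,\E\psi(\Nc)$.

For $x\in[0,M]$, replacing $\tau$ by $\tau-2\pi x/L$ changes its law by $o(1)$ in total variation. By \eqref{eq:phase}, it has the following effect:
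\begin{itemize}
\item $\xi_T$ becomes $\sigma_x\xi_T:=\xi_T(x+\cdot)/\xi_T(x)$;
\item $e^{ik\theta(\tau)}$ is multiplied by $e^{-i\pi kx}+o(1)$;
\item $\sgn Z(\tau)$ is multiplied by $\sgn\Xi_T(x)=\sgn\Re(e^{-i\pi x}\xi_T(x))$;
\item $A_T$ changes by $\log|\xi_T(x)|/\sqrt{\half\log L}$, which tends to zero in probability by (b).
\end{itemize}
Averaging over $x$, we obtain
$$I_T=\E\big[\psi(A_T)\,e^{ik\theta(\tau)}(\sgn Z(\tau))^j\,B_M(\xi_T)\big]+o(1),$$
where
$$B_M(\xi)=\frac1M\int_0^M\Phi(\sigma_x\xi)\,e^{-i\pi kx}\,\big(\sgn\Re(e^{-i\pi x}\xi(x))\big)^j\,dx .$$
By dominated convergence, the bounded functional $B_M$ is continuous at almost every realization of $\xi_\infty$. Together with (F4), this gives
\begin{equation}\label{eq:indep}
\limsup_{T\to\infty}\big|I_T-\kappa\,\E\psi(\Nc)\big|\le\sup|\psi|\cdot\E|B_M(\xi_\infty)-\kappa| .
\end{equation}
With $X=\Phi(\xi_\infty)$ we have
$$B_M(\xi_\infty)=\frac1M\int_0^MX_x\,e^{-i\pi kx}(-1)^{j\,n_\infty(x)}\,dx .$$
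If $j=0$, this tends to $\kappa$ in $L^2$ as $M\to\infty$, because the covariance of $X$ and $X_u$ tends to zero. If $j=1$, stationarity gives
$$\E|B_M(\xi_\infty)|^2\le\frac2M\int_0^M\big|\E\big[\overline X\,X_u\,(-1)^{n_\infty(u)}\big]\big|\,du,$$
which tends to zero by Lemma \ref{lem:parity}. Letting $M\to\infty$ in \eqref{eq:indep} completes the proof of Theorem \ref{thm:landscape}. \qed

\section{The arc length of the zeta curve}\label{sec:curve}

\subsection{Two consequences of pair correlation}

In this subsection and the next, $T$ runs through a sequence along which Hypothesis PC holds.

\begin{lemma}\label{lem:pc}
For every $M\ge1$:
\begin{enumerate}
\item[(i)] the probability that $E_T$ has two points in $[-M,M]$, possibly equal, at distance at most $\varepsilon$ is $O(M\varepsilon)+o(1)$;
\item[(ii)] for every integer $k\ne0$, we have $\displaystyle\E\Big|\sum_{0<x_\rho\le M}e^{2\pi ikx_\rho}\Big|^2\le3M+o(1)$.
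\end{enumerate}
\end{lemma}

\begin{proof}
Let $D_TN_T$ be the number of ordered pairs $(\rho,\rho')$ with $T<\gamma=\gamma'\le2T$, including the diagonal. Then $D_T\ge1-o(1)$. Consider two zeros with ordinates in $(T,2T]$, and put $u=(\gamma'-\gamma)L/2\pi$. The probability that both $x_\rho$ and $x_{\rho'}$ lie in $(0,M]$ is $(M-|u|)_+/N_T$. The only boundary effects come from $O(L^2)$ pairs near $T$ or $2T$. So for continuous $\phi$, Hypothesis PC gives
\begin{equation}\label{eq:pairs}
\E\sum_{0<x_\rho,x_{\rho'}\le M}\phi(x_\rho-x_{\rho'})=D_TM\phi(0)+\int_\R(M-|u|)_+\,\phi(u)\big(1-K(u)^2\big)\,du+o(1).
\end{equation}
Take $\phi=1$. Since $\int K^2=1$ and $\E\,n(M)=M+o(1)$, we get
$$\E\,\Delta(M)^2\ge(D_T-1)M+o(1).$$
By \eqref{eq:count}, the left-hand side is $O(\log(2+M))+o(1)$. As $M$ is arbitrary, $D_T\to1$. This is the argument of \cite{GM78,GLSS25}.

The expected number of pairs counted in (i) is at most $2M(D_T-1+2\varepsilon)+o(1)$, which proves (i). For (ii), take $\phi(u)=e^{2\pi iku}$ in \eqref{eq:pairs}. The first term is $M+o(1)$, the part involving $K^2$ is at most $M$, and
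$$\int_\R(M-|u|)_+\,e^{2\pi iku}\,du=\frac{\sin^2\pi kM}{(\pi k)^2}\le1 .\qedhere$$
\end{proof}

Since $\varphi_T(x_\rho)=\pi x_\rho-\theta(\tau)+o(1)$, part (ii) says that the angles $\theta(\gamma)$ are equidistributed modulo $\pi$ inside most long windows. This local statement is what allows us to restrict to the windows where $\zeta$ is large.

\subsection{Proof of Theorem \ref{thm:curve}}

Let $f$ be supported in $|w|\le r$. Denote by $\mu_T(f)$ the left-hand side of \eqref{eq:curve}. For $M\ge1$, put
$$\ell_T=\int_0^Mf(g_T(x))\,|g_T'(x)|\,dx .$$
By Fubini's theorem, and the bound $\zeta'(\half+it)\ll t^{1/2}$ near the endpoints,
\begin{equation}\label{eq:fubini}
\E\,\ell_T=M\mu_T(f)+o(1).
\end{equation}
The following unconditional lemma shows that sets of heights of small density carry little length. This includes the heights where $|\zeta|$ is of order one.

\begin{lemma}\label{lem:length}
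For $M\ge1$, $r>0$ and $T$ large,
$$\int_0^M\one_{|g_T(x)|\le r}\,|g_T'(x)|\,dx\ll_M r\,(1+\Lambda_{4M}).$$
\end{lemma}

\begin{proof}
On the real axis, $|g_T|=|Z_T|$ and, by \eqref{eq:phase},
\begin{equation}\label{eq:speed}
|Z_T'|\le|g_T'|\le|Z_T'|+4|Z_T| .
\end{equation}
The integral is therefore at most
$$4rM+\int_{-r}^r\#\{x\in[0,M]:Z_T(x)=v\}\,dv .$$
Put $b=Z_T(0)$. On $|z|\le4M$ we have $|Z_T-v|\le(|b|+r)e^{16M+\Lambda_{4M}}$. By Lemma \ref{lem:jensen} with $z_0=0$, the number of solutions of $Z_T(x)=v$ in $[0,M]$ is
$$\ll M+\Lambda_{4M}+\log\frac{|b|+r}{|b-v|}.$$
If $|b|\ge2r$, the last term is at most $\log3$. Otherwise it is at most $\log(3r/|b-v|)$. In both cases its integral over $[-r,r]$ is $O(r)$.
\end{proof}

We now introduce the integrals of $f$ over the lines through the origin,
$$F(\alpha)=\int_\R f(ve^{i\alpha})\,dv .$$
The function $F$ is continuous and $\pi$-periodic, and its mean is $\overline F=\frac1\pi\int_\C f(w)\,dA(w)/|w|$. Define
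$$\ell_T^*=\one_{A_T>0}\sum_{0<x_\rho\le M}F\big(\pi x_\rho-\theta(\tau)\big).$$

\begin{lemma}\label{lem:lines}
For every $M\ge1$, we have $\E|\ell_T-\ell_T^*|\to0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:length}, Corollary \ref{cor:sup} and \eqref{eq:count}, both variables are bounded in $L^2$. So it suffices to prove convergence in probability.

Let $\Omega$ be the event on which the following conditions hold:
\begin{itemize}
\item $\Lambda_{M+3}\le B$ and $|A_T|\ge\varepsilon$;
\item the points of $E_T$ in $[-M-1,M+1]$ are at distance more than $\varepsilon$ from each other, and from $0$ and $M$.
\end{itemize}
By Corollary \ref{cor:sup}, (F4) and Lemma \ref{lem:pc}(i), we can make $\limsup_T\P(\Omega^c)$ arbitrarily small by choosing $B$ large and $\varepsilon$ small. On $\Omega$, the zeros $y_\rho$ with $|x_\rho|\le M+1$ are simple and real. We claim that $\ell_T-\ell_T^*\to0$ uniformly on $\Omega$.

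Take any sequence of pairs $(T,\tau)$, with $T\to\infty$, for which $\Omega$ holds. After passing to a subsequence, the sign of $A_T$ is constant and $\Xi_T$ converges on $|z|<M+3$ to a function $\Xi$ with $\Xi(0)=1$. By Hurwitz's theorem and the separation, the zeros of $\Xi$ in $[0,M]$ are simple and interior. They are exactly the limits of the $x_\rho\in(0,M]$. Recall that $Z_T=b\,\Xi_T$, where $b=Z_T(0)$.

If $A_T\le-\varepsilon$, then $b\to0$. So $g_T'\to0$ uniformly on $[0,M]$, and $\ell_T\to0$, while $\ell_T^*=0$.

If $A_T\ge\varepsilon$, then $|b|\to\infty$. For large $T$, the set $\{x\in[0,M]:|Z_T(x)|\le r\}$ consists of one interval of length $O(1/|b|)$ around each $x_\rho\in(0,M]$. The function $Z_T$ maps this interval monotonically onto $[-r,r]$. On it, $\varphi_T=\pi x_\rho-\theta(\tau)+o(1)$ by \eqref{eq:phase}, and $|g_T'|=|Z_T'|+O(r)$ by \eqref{eq:speed}. The change of variable $v=Z_T(x)$ shows that the interval contributes $F(\pi x_\rho-\theta(\tau))+o(1)$ to $\ell_T$. The number of intervals is bounded, so $\ell_T-\ell_T^*\to0$.
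\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:curve}]
Let $\delta>0$. By Fej\'er's theorem, $F$ is uniformly within $\delta$ of a trigonometric polynomial $\overline F+\sum_{0<|k|\le k_0}c_ke^{2ik\alpha}$. Lemma \ref{lem:pc}(ii) then gives
$$\Big|\E\,\ell_T^*-\overline F\,\E\big[\one_{A_T>0}\,n(M)\big]\Big|\le\delta M+\sqrt{3M}\sum_{0<|k|\le k_0}|c_k|+o(1).$$
By \eqref{eq:count} and (F4),
$$\E\big[\one_{A_T>0}\,n(M)\big]=\frac M2+O\big(\sqrt{\log(2+M)}\big)+o(1).$$
Combining these estimates with \eqref{eq:fubini} and Lemma \ref{lem:lines}, we obtain
$$\limsup_T\Big|\mu_T(f)-\frac{\overline F}2\Big|\le\delta+O_{f,\delta}(M^{-1/2}).$$
We let $M\to\infty$, and then $\delta\to0$.
\end{proof}

\begin{rmk}
Only the two conclusions of Lemma \ref{lem:pc} were used, so the exact form of the sine kernel plays no role in Theorem \ref{thm:curve}. Some information on correlations is nevertheless needed for \eqref{eq:curve}. Suppose that almost all zeros were simple, on the line and well separated, with $\theta(\gamma)\in\frac\pi2\Z+o(1)$. Then the proof of Lemma \ref{lem:lines} would concentrate the arc length on the two coordinate axes. This scenario is a form of the Alternative Hypothesis \cite{LR20}, and we do not know how to exclude it.
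\end{rmk}

\subsection{Proof of Proposition \ref{prop:ray}}

No hypothesis is assumed here. The identity \eqref{eq:fubini} also holds for bounded measurable $f$. The upper bound therefore follows from Lemma \ref{lem:length} with $M=1$ and from Corollary \ref{cor:sup}.

For the rest we use the theorem of Alp\"oge and Furman \cite{AF26} (see also \cite{Lam26}): at least $(\frac23+o(1))N_T$ zeros with $T<\gamma\le2T$ lie on the critical line. Let $n_0$ be the number of real $y_\rho$ in $(0,M]$. Then $\E\,n_0\ge2M/3+o(1)$. By \eqref{eq:count} and (F4), we can fix absolute constants $M$ and $\varepsilon>0$ such that $\E[\one_{A_T<\varepsilon}\,n(M)]\le3M/5$ for large $T$. Hence $\E[\one_{A_T\ge\varepsilon}\,n_0]\ge M/20$. By the Cauchy--Schwarz inequality, \eqref{eq:count} and Corollary \ref{cor:sup}, there are absolute constants $B$ and $c_0>0$ such that the event
$$\Omega'=\{n_0\ge1,\ A_T\ge\varepsilon,\ \Lambda_{M+3}\le B\}$$
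has probability at least $c_0$ for large $T$.

Take any sequence of pairs $(T,\tau)$, with $T\to\infty$, for which $\Omega'$ holds. After passing to a subsequence, we may assume the following: $\Xi_T$ converges to a function $\Xi$ with $\Xi(0)=1$; a real zero $x_T\in(0,M]$ of $\Xi_T$ converges to some $y$; the sign of $Z_T(0)$ is constant; and $e^{i\varphi_T(y)}$ converges.

For small $\delta>0$, the number $\Xi(y+\delta)$ is non-zero, with a sign independent of $\delta$. So $Z_T(y+\delta)$ tends to infinity with a fixed sign, whereas $Z_T(x_T)=0$. By the intermediate value theorem, for each $v>0$ and large $T$, the function $g_T$ takes on $[x_T,y+\delta]$ a value of modulus $v$. Its argument is within $O(\delta)+o(1)$ of a fixed angle $\alpha$. Letting $\delta\to0$, we see that $ve^{i\alpha}$ is in the closure of the curve, for every $v$.

The same argument shows that along the subsequence, the curve $g_T([0,M+1])$ eventually has length at least $R-r$ in the annulus. Since the initial sequence was arbitrary, this holds everywhere on $\Omega'$ for large $T$. By \eqref{eq:fubini}, the lower bound follows with any $c<c_0/(M+1)$. \qed

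\section{The roots of $\zeta(s)=a$}\label{sec:apoints}

Fix $a\ne0$ and assume Hypothesis GUE. We write $\beta_a+i\gamma_a$ for the roots of $\zeta(s)=a$. We need two classical unconditional facts; see \cite{Lev75}.

The first is Landau's formula. The number of roots with $1<\gamma_a\le T$ is $\frac T{2\pi}\log\frac T{2\pi ec_a}+O(L)$, where $c_1=2$ and $c_a=1$ otherwise. In particular $N_a^-(T)+N_a^0(T)+N_a^+(T)\sim N_T$, and an interval of heights of length one contains $O(L)$ roots.

The second is Littlewood's lemma. For $\half\le\sigma\le1$ and $T/2\le T_1<T_2\le3T$,
\begin{equation}\label{eq:littlewood}
2\pi\sum_{\beta_a>\sigma,\ T_1<\gamma_a\le T_2}(\beta_a-\sigma)=\int_{T_1}^{T_2}\log|h_a(\sigma+it)|\,dt+O(L),
\end{equation}
where $h_a=(\zeta-a)/(1-a)$ if $a\ne1$, and $h_1(s)=2^s(\zeta(s)-1)$.

\subsection{A uniform bound}

Put $h=g_T-a$. We claim that for large $T$ there is always a point $z_0\in[0,2]$ such that
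\begin{equation}\label{eq:doubling}
\sup_{|z|\le8}|h(z)|\le3e^{\Lambda_8}|h(z_0)| .
\end{equation}
Indeed, the left-hand side is at most $|g_T(0)|e^{\Lambda_8}+|a|$. If $|g_T(0)|\ge2|a|$, we take $z_0=0$. Otherwise we note that $\varphi_T$ increases by more than $\pi$ on $[0,2]$. So we can choose $z_0$ with $g_T(z_0)\in ia\R$, and then $|h(z_0)|\ge|a|$.

Let $V_T^+$, $V_T^0$ and $V_T^-$ be the numbers of zeros of $h$ in the rectangle $Q=\{0\le\Re z\le1,\ |\Im z|\le1\}$ with respectively positive, zero and negative imaginary part. Let
$$W_T=\int_0^1\log\Big|\frac{h(x+i/2)}{h(x+i)}\Big|\,dx .$$
By \eqref{eq:doubling} and Lemma \ref{lem:jensen} with $R=2$, these four variables are $O(1+\Lambda_8)$. They are therefore bounded in $L^2$, and the limits of their expectations are given by their limits in law.

All four are functions of $A_T$, of $u_T=g_T(0)/|g_T(0)|$ and of $\xi_T$. By Theorem \ref{thm:landscape}(c) and Skorokhod's representation theorem, we may assume that almost surely
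$$(A_T,u_T,\xi_T)\longrightarrow(\Nc,u,\xi_\infty),$$
where the three limits are independent and $u$ is uniform on the unit circle. If $\Nc<0$, then $g_T(0)\to0$ and $h\to-a$. If $\Nc>0$, then $|g_T(0)|\to\infty$ and $h/g_T(0)\to\xi_\infty$.

\subsection{The roots close to the critical line}

If $\Nc<0$, then $h$ has no zero in $Q$ for large $T$.

Suppose that $\Nc>0$. By Hurwitz's theorem, for large $T$ the function $h$ has exactly one zero $z_T$ near each point $y$ of $E_\infty\cap[0,1]$, and no other zero in $Q$. The function $\xi_T$ also has exactly one zero $y_T$ near $y$. This zero is real, because the zeros of $\xi_T$ are symmetric about the real axis. From $\xi_T(z_T)=a/g_T(0)$ we get
$$z_T-y_T=\frac1{|g_T(0)|}\Big(\frac a{u\,\xi_\infty'(y)}+o(1)\Big).$$
Conditionally on $\Nc$ and $\xi_\infty$, the imaginary part of $a/(u\,\xi'_\infty(y))$ is positive with probability $\half$ and negative with probability $\half$. Since $\P(\Nc>0)=\half$ and $E_\infty$ has intensity one, we conclude that
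$$\E V_T^+\to\frac14,\qquad\E V_T^0\to0 .$$
The upper half-plane in $z$ corresponds to the right of the critical line. So by Fubini's theorem,
\begin{equation}\label{eq:near}
\#\Big\{T<\gamma_a\le2T:\ 0<\beta_a-\half\le\frac{2\pi}L\Big\}\sim\frac{N_T}4,\qquad N_a^0(T)=o(N_T).
\end{equation}

\subsection{The other roots}

Let $N^*$ be the number of roots with $T<\gamma_a\le2T$ and $\beta_a>\half+2\pi/L$. We apply \eqref{eq:littlewood} with $\sigma=\half+\pi/L$ and with $\sigma=\half+2\pi/L$, on the interval $[T-2\pi x/L,\,2T-2\pi x/L]$. We subtract the two formulas and average over $x\in[0,1]$. Every root contributes a non-negative amount to the difference. Each root counted in $N^*$ contributes $2\pi^2/L$, with $O(L)$ exceptions near the endpoints. Thus
$$\frac{2\pi^2}LN^*\le T\,\E W_T+O\Big(\frac TL\Big),\qquad\text{that is,}\qquad\pi\frac{N^*}{N_T}\le\E W_T+o(1).$$
The error term $O(T/L)$ accounts for the factor $2^s$ when $a=1$.

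Since $\xi_\infty$ has no zeros off the real axis, $W_T$ converges almost surely to
$$\one_{\Nc>0}\int_0^1\log\Big|\frac{\xi_\infty(x+i/2)}{\xi_\infty(x+i)}\Big|\,dx=\one_{\Nc>0}\int_0^1\!\!\int_{1/2}^1\Im\frac{\xi_\infty'}{\xi_\infty}(x+iv)\,dv\,dx .$$
It is proved in \cite[Section 4]{CNN17} that $\xi_\infty'/\xi_\infty$ is bounded in $L^1$ on compact subsets of the upper half-plane, and has mean zero there. As $\Nc$ is independent of $\xi_\infty$, it follows that $\E W_T\to0$. Hence $N^*=o(N_T)$.

Together with \eqref{eq:near}, this gives $N_a^+(T)\sim N_T/4$ and $N_a^0(T)=o(N_T)$. Landau's formula then gives $N_a^-(T)\sim3N_T/4$, and Theorem \ref{thm:apoints} is proved. \qed

\end{document}
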